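\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\IPD}{IPD}
\DeclareMathOperator{\Nonreg}{Nonreg}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}
\newcommand{\chet}{\ch^{\mathrm{et}}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
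\newcommand{\cV}{\mathcal V}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{assumptions}[equation]{Assumptions}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}

\begin{document}

\title[The Sharp Vanishing Range for the Higher Herbrand Difference]{Weights of Matrix Factorizations and the Sharp Vanishing Range for the Higher Herbrand Difference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a local complete intersection of dimension $d$ and codimension $c$, of any characteristic and with any singularities. For a finitely generated module $M$, let $s(M)$ be the dimension of the locus where $M$ has infinite projective dimension. We bound, in terms of $s(M)$, the Adams weights of $M$ that are detected by Euler characteristics of matrix factorizations.

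We deduce that the higher Herbrand difference $h^R_c(M,N)$ and Dao's invariant $\eta^R_c(M,N)$ vanish whenever they are defined and
$\lceil (d+s(M))/2\rceil+\lceil (d+s(N))/2\rceil<d+c$.
This holds, for instance, if $s(M)+s(N)\le 2c-3$, or if the singular locus of $R$ has dimension at most $c-2$. The inequality is optimal for all values of the four parameters.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the asymptotic behavior of $\Ext$ and $\Tor$ over a local complete intersection $R=Q/(f_1,\dots,f_c)$. Here $(Q,\fm,k)$ is a regular local ring of dimension $n$, the elements $f_1,\dots,f_c\in\fm$ form a regular sequence, $c\ge1$, and $d=n-c$ is the dimension of $R$. All $R$-modules are finitely generated. Walker \cite{Walker} proved that two invariants of pairs of $R$-modules, $h_c$ and $\eta_c$, vanish for isolated singularities of codimension at least two on varieties in characteristic $0$. Our aim is to find the exact range of such vanishing, with no hypothesis on the characteristic or on the singularities.

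In place of the singular locus $\Nonreg(R)$ we use a subset of it attached to each module. Let $\IPD(M)$ be the closed set of primes $\fp$ such that $M_\fp$ has infinite projective dimension over $R_\fp$, and put
$$
s(M):=\dim\big(\IPD(M)\cup\{\fm\}\big),\qquad
\rho(M):=\left\lceil\frac{d+s(M)}{2}\right\rceil .
$$

An $R$-module $N$ is also a module over the hypersurface $Q/f_1$, and so it determines a matrix factorization $E_N$ of $f_1$. Two matrix factorizations $E,F$ of $f_1$ whose supports meet only at $\fm$ have an Euler characteristic $\chi(E,F)$. For a prime $\ell$ invertible in $k$, Brown, Miller, Thompson and Walker \cite{BMTW} define an $\ell$-th Adams operation $\psi$ on matrix factorizations with supports. Our main technical result says that, as far as $\chi$ and $\psi$ can tell, $N$ behaves like a module of dimension at most $\rho(N)$.

\begin{thm}\label{IntroWeights}
Assume $Q$ is complete and $k$ is algebraically closed. Let $N$ be a maximal Cohen-Macaulay $R$-module and $E$ a matrix factorization of $f_1$ with $\supp(E)\cap\IPD(N)\subseteq\{\fm\}$. Then the function $i\mapsto\chi(E,\psi^iE_N)$, $i\ge0$, is a $\bQ$-linear combination of the functions $i\mapsto\ell^{iw}$ with $n-\rho(N)\le w\le 2n$.
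\end{thm}

We now recall the invariants to which this will be applied. Suppose $\Ext^i_R(M,N)$ has finite length for $i\gg0$; by \cite[6.1]{ABSupport} this is equivalent to the same condition on $\Tor^R_i(M,N)$. For large $i$ the lengths of $\Ext^{2i}_R(M,N)$ and $\Ext^{2i+1}_R(M,N)$ are polynomials in $i$ of degree less than $c$. If $a$ and $b$ are the respective coefficients of $i^{c-1}$, the {\em higher Herbrand difference} of Celikbas and Dao \cite{CD} is
$$
h^R_c(M,N):=\frac{a-b}{c\,2^c}.
$$
The same recipe applied to $\Tor$ gives Dao's invariant $\eta^R_c(M,N)$ \cite{DaoAsymptotic}. For $c=1$ it is one half of Hochster's theta pairing.

\begin{thm}\label{IntroMain}
Let $Q$ be any regular local ring and $R=Q/(f_1,\dots,f_c)$ as above. Let $M$ and $N$ be $R$-modules such that $\Ext^i_R(M,N)$ has finite length for $i\gg0$. If
\begin{equation}\label{range}
\left\lceil\frac{d+s(M)}{2}\right\rceil+\left\lceil\frac{d+s(N)}{2}\right\rceil<d+c,
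\end{equation}
then $h^R_c(M,N)=0$ and $\eta^R_c(M,N)=0$.
\end{thm}

Condition \eqref{range} reads $\rho(M)+\rho(N)<\dim Q$, in analogy with Serre's vanishing theorem. It cannot be weakened for any values of the parameters:

\begin{thm}\label{IntroSharp}
Let $k$ be an infinite field, and let $c\ge1$ and $0\le s,t\le d$ be integers with
$\lceil (d+s)/2\rceil+\lceil (d+t)/2\rceil\ge d+c$.
There are a local complete intersection $R$ over $k$, of dimension $d$ and codimension $c$, and $R$-modules $M,N$ with
$$
s(M)\le s,\qquad s(N)\le t,\qquad \dim\Nonreg(R)\le\max(s,t),
$$
such that $h^R_c(M,N)$ and $\eta^R_c(M,N)$ are defined and non-zero.
\end{thm}

Some special cases of \eqref{range} are worth recording.

\begin{cor}\label{IntroCor}
The invariants $h^R_c(M,N)$ and $\eta^R_c(M,N)$ vanish whenever they are defined, in each of the following situations:
\begin{enumerate}
\item $s(M)+s(N)\le 2c-3$;
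\item $\dim\Nonreg(R)\le c-2$;
\item $\dim\Nonreg(R)\le c-1$ and $d+c$ is odd;
\item $d<c$;
\item $d\le 2c-2$ and $M$ or $N$ is locally free on the punctured spectrum.
\end{enumerate}
\end{cor}

Most earlier results concern isolated singularities, for which $s(M)=s(N)=0$. For these, Moore, Piepmeyer, Spiroff and Walker proved that $\eta_c=0$ for $c\ge2$ in the standard graded case and conjectured it in general \cite[2.4]{MPSW}. Walker \cite[Theorem 1.2]{Walker} proved it for $Q$ smooth over a field of characteristic $0$. Over a non-local ring the invariants are sums of local ones, so both the conjecture and Walker's theorem are contained in (2). The case $c=1$ of (3) is Dao's conjecture \cite[3.15]{DaoDecent} on the theta pairing, for which see \cite{BvS,PV,WalkerTheta}. For non-isolated singularities, the closest work we know is that of Jorgensen, \c{S}ega and Thompson \cite{JST}. They use Hilbert series to obtain vanishing for graded modules over graded rings, in terms of $\dim M$ and $\dim N$, and their Theorem 1 includes the graded case of (4). They also treat the invariants $h_e$ with $e<c$. We do not, and Example \ref{ex:complexity} shows that $c$ cannot be replaced by the complexity in (1).

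The proof uses several known ideas. The passage to a suitable hypersurface is as in \cite{Walker}. That Lefschetz theorems should account for the vanishing is the point of view of \cite{MPSW,BvS,WalkerTheta}. Chern characters of two-periodic complexes appear in \cite{PVWitten}, and the theta pairing is related to Chow groups in \cite{DK}. The final comparison of eigenvalues is the method of Gillet and Soul\'e \cite{GS}, as adapted in \cite{BMTW}. Two further steps, both in Section \ref{sec:geometry}, handle non-isolated singularities. A connectedness argument produces a hypersurface over which $\supp(E_M)$ meets $\IPD(N)$ only at $\fm$, even when $\IPD(M)\cap\IPD(N)$ is large. A deformation of $N$ then lets us shrink $\supp(E_M)$ to a point without decreasing $n-\rho(N)$.

\section{Chern characters for two-periodic complexes}

This section proves a numerical form of the local Lefschetz theorem. The facts we need from \'etale cohomology are collected in Appendix \ref{app}.

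\begin{assumptions}\label{assume}
Until the end of Section \ref{sec:weights}, and in the Appendix:
\begin{itemize}
\item $(Q,\fm,k)$ is a complete regular local ring of dimension $n$, and $k$ is algebraically closed.
\item $f_1,\dots,f_c\in\fm$ is a regular sequence with $c\ge1$. We put $R=Q/(f_1,\dots,f_c)$, $d=n-c$, $X=\Spec Q$ and $V=\Spec R$.
\item $\ell$ is a prime invertible in $k$. We fix an identification of the $\ell$-th roots of unity in $Q$ with those in $\mathbb C$.
\end{itemize}
\end{assumptions}

\subsection{Localized Chern characters}

We use intersection theory over the regular base $X$; see \cite[Chapter 18 and \S20.1]{Fulton} and \cite{Roberts}. For a projective $Q$-scheme $Z$, let $A_j(Z)$ be the Chow group of $j$-dimensional cycles with rational coefficients. A bounded complex $\cP$ of vector bundles on $Z$ that is exact off a closed subset $Y$ has localized Chern characters $\ch_w(\cP):A_j(Z)\to A_{j-w}(Y)$. They are additive in $\cP$ and satisfy the projection formula. The Riemann-Roch isomorphism $\tau:G_0(Z)_\bQ\to A_*(Z)$ commutes with proper push-forward and with restriction to open subsets, and
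\begin{equation}\label{localRR}
\tau\Big(\sum_i(-1)^i[\cH_i(\cP\otimes\cG)]\Big)=\ch(\cP)\cap\tau(\cG)\quad\text{in }A_*(Y)
\end{equation}
for every coherent sheaf $\cG$. We have $\tau(Q)=[X]$ and $\tau(R)=[V]$. For an $R$-module $N$, let $\tau_j(N)\in A_j(V)$ be the $j$-th component of $\tau(N)$ and set
$$
N_{(j)}:=\tau^{-1}(\tau_j(N))\in G_0(R)_\bQ .
$$

Suppose $Z$ is integral. Call a complex {\em elementary} if it is a shift of an inclusion $\cL(-D)\to\cL$, where $\cL$ is a line bundle and $D$ is an effective Cartier divisor, possibly empty, supported in $Y$. With $\lambda=c_1(\cL)$ and $\delta=c_1(\cO(D))$, one has
\begin{equation}\label{elementary}
\ch\big(\cL(-D)\to\cL\big)\cap[Z]=e^{\lambda}\,\frac{1-e^{-\delta}}{\delta}\cap[D].
\end{equation}
A {\em model} of $Z$ is a normal integral scheme with a projective birational morphism to $Z$. The next lemma is a form of the splitting principle for complexes \cite{Roberts}.

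\begin{lem}\label{lem:split}
If $Z$ is integral and $Y\ne Z$, then on some model of $Z$ the pull-back of $\cP$ has a filtration whose quotients are elementary, with divisors lying over $Y$.
\end{lem}

\begin{proof}
A subspace of the generic fiber of a vector bundle extends to a subbundle on some model: take the closure of the corresponding point of the Grassmann bundle and normalize. Apply this to the kernels of the differentials of $\cP$, obtaining subbundles $\cK_i\subseteq\cP_i$. Then $\cP$ is filtered with quotients $\cP_i/\cK_i\to\cK_{i-1}$, and these maps are isomorphisms away from the preimage of $Y$. Choose full flags in the generic fibers of source and target that correspond to each other, and extend them in the same way. The maps become triangular, so their diagonal entries are also isomorphisms away from the preimage of $Y$.
\end{proof}

Let $P$ be a finite complex of finite free $Q$-modules that is exact off $V$. For an $\ell$-th root of unity $\zeta$, let $(P^{\otimes\ell})^{(\zeta)}$ be the $\zeta$-eigenspace of the cyclic permutation of the factors. The eigenspaces for $\zeta\neq1$ are isomorphic to one another. The {\em cyclic Adams operation} is given by
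\begin{equation}\label{psi}
\psi P:=\sum_\zeta\zeta\,[(P^{\otimes\ell})^{(\zeta)}]=[(P^{\otimes\ell})^{(1)}]-[(P^{\otimes\ell})^{(\zeta_0)}],\qquad\zeta_0\ne1 .
\end{equation}
For the Gillet-Soul\'e operations, the following lemma is due to Kurano and Roberts \cite[3.1]{KR}.

\begin{lem}\label{lem:psich}
We have $\ch_w(\psi P)\cap[X]=\ell^w\ch_w(P)\cap[X]$ in $A_{n-w}(V)$.
\end{lem}

\begin{proof}
By the projection formula we may work on a model $Z$ of $X$ on which $P$ is filtered with elementary quotients $K_a$. Then $P^{\otimes\ell}$ has an equivariant filtration with associated graded $(\bigoplus_aK_a)^{\otimes\ell}$. The mixed terms are permuted freely and contribute nothing to \eqref{psi}. Shifting changes the sign of both sides, so it remains to treat $K=(\cL(-D)\to\cL)$. Diagonalizing the action on $\cO(-D)^{\oplus\ell}$ gives
$$
K^{\otimes\ell}\cong\cL^{\ell-1}\otimes K\otimes\bigotimes_{\zeta\ne1}\big(\cO(-D)\xrightarrow{0}\cO\big),
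$$
where the permutation acts by $\zeta$ on the copy of $\cO(-D)$ indexed by $\zeta$. Thus $\psi$ multiplies \eqref{elementary} by $e^{(\ell-1)\lambda}\prod_{\zeta\ne1}(1-\zeta e^{-\delta})$. The result is $e^{\ell\lambda}\,\frac{1-e^{-\ell\delta}}{\delta}\cap[D]$, as required.
\end{proof}

\subsection{A numerical Lefschetz theorem}

Let $C=(C_1\xrightarrow{\alpha}C_0\xrightarrow{\beta}C_1)$ be a two-periodic complex of finite free $R$-modules such that $C_\fp$ is contractible for every $\fp\ne\fm$. The formula
$$
\chi_C(L):=\len H_0(C\otimes_RL)-\len H_1(C\otimes_RL)
$$
defines a linear form on $G_0(R)_\bQ$.

\begin{thm}\label{thm:lefschetz}
Let $N$ be an $R$-module that is locally free off a non-empty closed subset $S\subseteq V$ of dimension $s$. Then
$$
\chi_C(N_{(j)})=0\quad\text{for}\quad\lceil(d+s)/2\rceil<j<d .
$$
\end{thm}

\begin{proof}
Put $q=d-j$. The hypothesis gives
\begin{equation}\label{numerics}
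0<2q\le d-s-2\quad\text{and}\quad j>s .
\end{equation}

{\em Step 1: a formula for $\chi_C$.}
Since $R$ is Cohen-Macaulay of dimension at least two, $U=V\setminus\{\fm\}$ is connected. On $U$ the kernels of $\beta$ and $\alpha$ are subbundles of $C_0$ and $C_1$. They define a section over $U$ of a product of two Grassmann bundles on $V$; let $\tilde V$ be its scheme-theoretic closure. The map $\tilde V\to V$ is projective and is an isomorphism over $U$. On $\tilde V$ the kernels extend to subbundles $\cK_0\subseteq C_0$ and $\cK_1\subseteq C_1$, and the differentials induce maps
$$
\bar\alpha:C_1/\cK_1\to\cK_0,\qquad\bar\beta:C_0/\cK_0\to\cK_1
$$
that are isomorphisms off the closed fiber $\tilde F$. We view each as a complex in degrees $1$ and $0$.

Let $Z\to\tilde V$ be projective, with composite $\pi:Z\to V$, and let $\cG$ be a coherent sheaf on $Z$. The subcomplex $\cK\otimes\cG$ of $C\otimes\cG$ and the quotient by it have zero differentials. The connecting maps are $\bar\alpha_\cG=\bar\alpha\otimes\cG$ and $\bar\beta_\cG=\bar\beta\otimes\cG$. Hence, in the Grothendieck group of the closed fiber of $Z$,
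$$
[\cH_0(C\otimes\cG)]-[\cH_1(C\otimes\cG)]
=[\coker\bar\alpha_\cG]-[\ker\bar\alpha_\cG]-[\coker\bar\beta_\cG]+[\ker\bar\beta_\cG].
$$
The Euler characteristic of the left side is $\sum_i(-1)^i\chi_C(H^i(Z,\cG))$, by the two spectral sequences for the tensor product of $C$ with a finite \v{C}ech complex of $\cG$. Applying \eqref{localRR} to the right side and taking $[\cG]=\tau^{-1}(z)$ by linearity, we obtain
\begin{equation}\label{chiformula}
\chi_C(\tau^{-1}\pi_*z)=\deg\big((\ch_j(\bar\alpha)-\ch_j(\bar\beta))\cap z\big)\quad\text{for }z\in A_j(Z).
\end{equation}

{\em Step 2: a cycle representing $\tau_j(N)$.}
Write $[V]=\sum_am_a[V_a]$ with the $V_a$ integral. A finite set of generators of $N$ maps $V_a\setminus S$ to a Grassmannian. By Lemma \ref{lem:split} and its proof, there is a model $\pi_a:Z_a\to V_a$, factoring through $\tilde V$, on which
\begin{itemize}
\item the pull-back of $N|_{V\setminus S}$ extends to a vector bundle $\cN_a$ with a full flag of subbundles, and
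\item $\bar\alpha$ and $\bar\beta$ are filtered with elementary quotients.
\end{itemize}
We claim that
$$
\tau_j(N)=\sum_am_a\,\pi_{a*}\big(\ch_q(\cN_a)\cap[Z_a]\big).
$$
Indeed, both sides restrict to $\ch_q(N|_{V\setminus S})\cap[V\setminus S]$ on $V\setminus S$, and $A_j(S)=0$ because $j>s$.

Fix $a$ and drop it from the notation, and let $F$ be the closed fiber of $Z$. By \eqref{chiformula} and Proposition \ref{prop:homnum}, it suffices to show that
\begin{equation}\label{product}
u|_Z\cdot\chet_q(\cN)=0\ \text{ in }H^{2d}_F(Z),\quad\text{where }\ u:=\chet_j(\bar\alpha)-\chet_j(\bar\beta)\in H^{2j}_{\tilde F}(\tilde V).
\end{equation}

{\em Step 3: vanishing in cohomology.}
Let $\tilde S\subseteq\tilde V$ and $S_Z\subseteq Z$ be the preimages of $S$. The image of $u$ in $H^{2j}(\tilde V)$ is
$$
\chet_j(\cK_0)-\chet_j(C_1/\cK_1)-\chet_j(\cK_1)+\chet_j(C_0/\cK_0)=\chet_j(C_0)-\chet_j(C_1)=0 .
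$$
Since $\tilde S\setminus\tilde F=S\setminus\{\fm\}$, there is an exact sequence
$$
H^{2j-1}(S\setminus\{\fm\})\to H^{2j}_{\tilde F}(\tilde S)\to H^{2j}(\tilde S).
$$
Its first term is zero by Theorem \ref{thm:gabber}(1) and \eqref{numerics}. Thus $u|_{\tilde S}=0$, and so $u|_{S_Z}=0$ in $H^{2j}_F(S_Z)$.

On the other hand, $H^{2q}(V)=0$ because $V$ is strictly local and $q>0$, and $H^{2q+1}_S(V)=0$ by Theorem \ref{thm:gabber}(2) and \eqref{numerics}. Hence $H^{2q}(V\setminus S)=0$. It follows that $\chet_q(\cN)$ vanishes on $Z\setminus S_Z$ and lifts to some $v\in H^{2q}_{S_Z}(Z)$. The class in \eqref{product} is the image of $(u|_{S_Z},v)$ under the product $H^{2j}_F(S_Z)\times H^{2q}_{S_Z}(Z)\to H^{2d}_F(Z)$, and so it is zero.
\end{proof}

\section{Relationship with matrix factorizations}

Apart from Proposition \ref{prop:isolated}, this section reviews known material.

\subsection{Euler characteristics and Adams operations}

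A {\em matrix factorization} of an element $g$ of a Noetherian ring is a $\Z/2$-graded finite free module $E$ with an odd endomorphism whose square is $g$. Its {\em support} is the closed set of primes $\fq$ such that $E_\fq$ is not contractible. Equivalently, $g\in\fq$ and the complex $E\otimes\kappa(\fq)$ is not exact; to see this, lift a contraction from $\kappa(\fq)$ and use Nakayama's lemma. It follows that supports commute with base change, and that
$$
\supp(E^*)=\supp(E),\qquad\supp(E\otimes F)=\supp(E)\cap\supp(F).
$$
If the ring is regular and $g=0$, then $\supp(E)$ is the support of the homology of $E$ \cite[2.3]{BMTW}.

Let $K_0^Y(Q,g)$ be the Grothendieck group of matrix factorizations of $g\in Q$ with support in a closed set $Y$. When $Y\cap Y'\subseteq\{\fm\}$, there is a bilinear pairing on $K_0^Y(Q,g)\times K_0^{Y'}(Q,g)$ given by
$$
\chi(E,F):=\len H^0\Hom(E,F)-\len H^1\Hom(E,F).
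$$
The complex $\Hom(F,E)$ is the $Q$-dual of $\Hom(E,F)$. For a module of finite length, $\Ext^i_Q(-,Q)$ vanishes for $i\ne n$ and preserves length for $i=n$. Therefore
\begin{equation}\label{symmetry}
\chi(F,E)=(-1)^n\chi(E,F).
\end{equation}

If $E$ is a matrix factorization of $g$, formula \eqref{psi} produces factorizations of $\ell g$. Dividing their even-to-odd differentials by $\ell$ defines $\psi E$.

\begin{thm}[Brown-Miller-Thompson-Walker {\cite[2.10 and \S3]{BMTW}}]\label{thm:BMTW}
This construction gives group endomorphisms $\psi$ of the groups $K_0^Y(Q,g)$ that commute with tensor products and with extension of scalars. On $K_0^{\{\fm\}}(Q,0)$, the operation $\psi$ multiplies $\len H^0-\len H^1$ by $\ell^n$.
\end{thm}

The dual of the $\zeta$-eigenspace is the $\zeta^{-1}$-eigenspace of the dual, so $\psi$ also commutes with duals. Since $\Hom(E,F)=E^*\otimes F$, we get
\begin{equation}\label{scaling}
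\chi(\psi E,\psi F)=\ell^n\chi(E,F).
\end{equation}

\subsection{Graded factorizations and modules over $R$}

Let $A=Q[T_1,\dots,T_c]$, with each $T_i$ in cohomological degree $2$, and let $W=\sum_if_iT_i$. We use the graded version of the twisted matrix factorizations of \cite{BW,Walker}.

\begin{defn}
A {\em graded factorization} is a pair $G=(P\otimes_QA,D)$, where $P$ is a graded finite free $Q$-module and $D$ is an $A$-linear endomorphism of degree $1$ with $D^2=W$. Setting all $T_i=0$ makes $P$ a complex on which each $f_i$ is null-homotopic. We say $G$ {\em represents} an $R$-module $N$ if $P$ is a $Q$-free resolution of $N$. Setting $T_1=1$ and $T_2=\dots=T_c=0$ gives a matrix factorization $E_G$ of $f_1$.
\end{defn}

A graded factorization representing $N$ is the same as a system of higher homotopies on a finite resolution of $N$, so one exists by \cite[7.1]{Eisenbud}. We write $G_N$ for any choice of one, and $E_N$ for $E_{G_N}$. There is an isomorphism of graded $Q$-modules
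\begin{equation}\label{ext}
H^*\Hom_A(G_M,G_N)\cong\Ext^*_R(M,N).
\end{equation}
Indeed, the augmentation $G_N\to N\otimes_QA$ induces a quasi-isomorphism on $\Hom_A(G_M,-)$, whose target is $\Hom_R(-,N)$ applied to the Shamash-Eisenbud resolution of $M$; see \cite[7.2]{Eisenbud} and \cite[\S3]{ABCodim}.

The support of $G_N$ is a cone in $\Spec A$. Let $\Sigma_N\subseteq\bP^{c-1}_Q=\Proj A$ be the corresponding closed set. Write $p:\bP^{c-1}_Q\to X$ for the projection and $\sigma$ for its section $[1:0:\dots:0]$.

\begin{lem}\label{lem:supports}
Let $M$ and $N$ be $R$-modules.
\begin{enumerate}
\item $p(\Sigma_N)=\IPD(N)$, and $\supp(E_N)=\sigma^{-1}(\Sigma_N)\subseteq\IPD(N)$.
\item If $\Ext^i_R(M,N)$ has finite length for $i\gg0$, then $\Sigma_M\cap\Sigma_N\subseteq\bP^{c-1}_k$ and
$$
\chi(E_M,E_N)=2^c\,c!\;h^R_c(M,N).
$$
\end{enumerate}
\end{lem}

\begin{proof}
The set $\Sigma_M\cap\Sigma_N$ is the support of the sheaf attached to the finitely generated $A$-module \eqref{ext}. So $\fp$ lies in $p(\Sigma_M\cap\Sigma_N)$ if and only if $\Ext^i_R(M,N)_\fp\ne0$ for infinitely many $i$. This gives the inclusion in (2). Applied to the pairs $(N,N)$ and $(N,R/\fp)$, it gives $p(\Sigma_N)=\IPD(N)$. The rest of (1) holds because supports commute with base change.

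By \eqref{ext} for the ring $Q/f_1$, we have $\chi(E_M,E_N)=2h_1^{Q/f_1}(M,N)$. Put $R_e=Q/(f_1,\dots,f_e)$. The change of rings formula $h_{e-1}^{R_{e-1}}(M,N)=2e\,h_e^{R_e}(M,N)$ for $e\ge2$, from \cite[3.4]{CD}, completes the proof.
\end{proof}

We can now treat the case of Theorem \ref{IntroWeights} in which $E$ is supported at the closed point.

\begin{prop}\label{prop:isolated}
Let $N$ be a maximal Cohen-Macaulay $R$-module and $E$ a matrix factorization of $f_1$ with $\supp(E)\subseteq\{\fm\}$. Then $i\mapsto\chi(E,\psi^iE_N)$ is a $\bQ$-linear combination of the functions $\ell^{iw}$ with $n-\rho(N)\le w\le n$.
\end{prop}

\begin{proof}
The two-periodic complex $C=E^*\otimes_QR$ is contractible at each non-maximal prime. For any graded factorization $G=(P\otimes A,D)$ we have
\begin{equation}\label{spectral}
\chi(E,E_G)=\sum_l(-1)^l\chi_C(H_l(P)).
\end{equation}
To see this, unfold $E^*$ to a $\Z$-graded periodic sequence, and filter $\Hom(E,E_G)=E^*\otimes_QP$ by the degree in $E^*$. The differential of $P$ preserves this degree, that of $E^*$ raises it by one, and the other terms raise it by at least two. The filtration is finite in each total degree. The resulting periodic spectral sequence has second page $H^*(C\otimes_RH_*(P))$, which has finite length terms, and \eqref{spectral} follows.

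Formula \eqref{psi}, followed by the substitution $T_i\mapsto T_i/\ell$, defines $\psi$ on formal integer combinations of graded factorizations. It does not enlarge supports and it commutes with $G\mapsto P$. It also commutes with $G\mapsto E_G$, because the two ways of dividing by $\ell$ are conjugate under the automorphism that is $\ell^{\lfloor l/2\rfloor}$ in homological degree $l$. Therefore \eqref{spectral}, \eqref{localRR} and Lemma \ref{lem:psich} give
$$
\chi(E,\psi^iE_N)=\sum_{j=0}^d\ell^{i(n-j)}\chi_C(N_{(j)}).
$$
We must show that the terms with $j>\rho(N)$ vanish. Being maximal Cohen-Macaulay, $N$ is locally free off $S=\IPD(N)\cup\{\fm\}$, so Theorem \ref{thm:lefschetz} covers $\rho(N)<j<d$.

Suppose $j=d>\rho(N)$. Then $S$ has codimension at least two in the Cohen-Macaulay scheme $V$, so $V\setminus S$ is connected and $N$ has constant rank on it. Hence $N_{(d)}$ is a multiple of $[R]$. Finally, $\chi_C(R)=\chi(E,E_R)=0$ by \eqref{spectral}, since $E_R$ has empty support by Lemma \ref{lem:supports}(1).
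\end{proof}

\section{Two results on the geometry of supports}\label{sec:geometry}

\subsection{Choosing the hypersurface}

The finite length condition on $\Ext$ allows $\IPD(M)\cap\IPD(N)$ to have positive dimension. We show that a good choice of $f_1$ still separates each of these sets from the support of the other matrix factorization.

\begin{lem}\label{lem:connected}
Let $(B,\fm,k)$ be a complete local domain of positive dimension. Let $\Sigma,\Sigma'\subseteq\bP^{c-1}_B$ be closed subsets that map onto $\Spec B$ and satisfy $\Sigma\cap\Sigma'\subseteq\bP^{c-1}_k$. If $\Sigma$ is irreducible, then it does not contain $\bP^{c-1}_k$.
\end{lem}

\begin{proof}
Suppose it does. The projection $\Sigma\times_B\Sigma'\to\Sigma$ is proper and surjective, so some irreducible component $\Gamma$ of the source maps onto $\Sigma$. Give $\Gamma$ its reduced structure. Its closed fiber maps onto $\bP^{c-1}_k$ and so has dimension at least $c-1$.

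Let $\Lambda$ be the bihomogeneous coordinate ring of $\Gamma$, a quotient of the ring $B[T_1,\dots,T_c,T'_1,\dots,T'_c]$. It is a domain, graded by total degree, with $\Lambda_0=B$ and $\dim\Lambda/\fm\Lambda\ge c+1$. Since $B$ is complete, the completion of $\Lambda$ at $(\fm,T,T')$ is $\hat\Lambda=\prod_i\Lambda_i$, which is again a domain. As $\fm\ne0$, we have $\dim\hat\Lambda\ge c+2$.

Grothendieck's connectedness theorem \cite[XIII.2.1]{SGA2} implies that, in a complete local domain of dimension at least $c+2$, the zero locus of $c$ elements stays connected when the closed point is removed. Apply this to $J=(T_1-T_1',\dots,T_c-T'_c)$. A prime of $\Lambda$ that contains $J$ but not all of the $T_i$ determines a point of $\Sigma\cap\Sigma'$, and hence contains $\fm$. Therefore
$$
V(J\hat\Lambda)=V\big((T,T')\hat\Lambda\big)\cup V\big((J,\fm)\hat\Lambda\big).
$$
The first set on the right is $\Spec B$, and the second has dimension at least $(c+1)-c=1$. Both have positive dimension, and they meet only in the closed point. This is a contradiction.
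\end{proof}

\begin{prop}\label{prop:hypersurface}
Suppose $\Ext^i_R(M,N)$ has finite length for $i\gg0$. After changing the generators $f_1,\dots,f_c$ by an element of $GL_c(Q)$, we have
$$
\supp(E_M)\cap\IPD(N)\subseteq\{\fm\}\quad\text{and}\quad\supp(E_N)\cap\IPD(M)\subseteq\{\fm\}.
$$
\end{prop}

\begin{proof}
Let $\Sigma$ be an irreducible component of $\Sigma_M\cap p^{-1}(\IPD(N))$ that is not contained in the closed fiber, and write $p(\Sigma)=\Spec B$ with $B=Q/\fp$. By Lemma \ref{lem:supports}, the sets $\Sigma$ and $\Sigma'=\Sigma_N\cap\bP^{c-1}_B$ satisfy the hypotheses of Lemma \ref{lem:connected}. So $\Sigma$ meets $\bP^{c-1}_k$ in a proper closed subset. The same holds with $M$ and $N$ interchanged.

Choose a $k$-point of $\bP^{c-1}_k$ outside these finitely many subsets. After a linear change of the $T_i$ over $Q$, and the dual change of the $f_i$, it is $[1:0:\dots:0]$. For each $\Sigma$ as above, $\sigma^{-1}(\Sigma)$ is then a closed subset of $X$ not containing $\fm$, and so it is empty. Now apply Lemma \ref{lem:supports}(1).
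\end{proof}

\subsection{Deforming a module}

The following lifting argument is in the style of Tougeron's implicit function theorem.

\begin{prop}\label{prop:deform}
Let $G$ represent a maximal Cohen-Macaulay $R$-module $N$, and let $x\in\fm$ annihilate $\Ext^2_R(N,N)$. Put
$$
Q'=Q[[y]],\qquad R'=Q'/(f_1+x^2y,f_2,\dots,f_c).
$$
Then there is a graded factorization $G'$ of $W+x^2yT_1$ over $Q'$, with $G'/yG'=G$, that represents a maximal Cohen-Macaulay $R'$-module $N'$. Moreover,
$$
\dim Q'-\rho(N')\ge\dim Q-\rho(N).
$$
\end{prop}

\begin{proof}
The ring $R'$ is a complete intersection of dimension $d+1$, and $R'/y=R$. Let $D$ be the differential of $G$. By \eqref{ext}, $x$ kills $H^2$ of the complex $(\End_A(G),[D,-])$. We construct a series $\epsilon=\sum_{m\ge1}\epsilon_my^m$, with $\epsilon_m\in\End^1_A(G)$, such that
\begin{equation}\label{MC}
[D,\epsilon]=x\,(yT_1-\epsilon^2).
\end{equation}
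Suppose $\epsilon=\sum_{1\le i<m}\epsilon_iy^i$ satisfies \eqref{MC} modulo $y^m$. It is divisible by $y$ and commutes with the right side of \eqref{MC}, so
$$
[D,\epsilon^2]=[D,\epsilon]\,\epsilon-\epsilon\,[D,\epsilon]\equiv0\pmod{y^{m+1}}.
$$
Thus the coefficient $z$ of $y^m$ in $yT_1-\epsilon^2$ is a cycle of degree $2$. Choose $\epsilon_m$ with $[D,\epsilon_m]=xz$. Then $\epsilon+\epsilon_my^m$ satisfies \eqref{MC} modulo $y^{m+1}$.

Since $\End^1_A(G)$ is a finite $Q$-module, $D'=D+x\epsilon$ is an endomorphism of $G\otimes_QQ'$ of degree $1$. By \eqref{MC}, its square is $W+x^2yT_1$. This defines $G'$.

The complex $P'$ underlying $G'$ reduces modulo $y$ to a resolution of $N$. By Nakayama's lemma, $P'$ resolves an $R'$-module $N'$ on which $y$ is a non-zero-divisor, and $N'/yN'=N$. Hence $N'$ is maximal Cohen-Macaulay, and it is free at every prime containing $y$ at which $N$ is free. So $\IPD(N')\cap V(y)\subseteq\IPD(N)$, which gives $s(N')\le s(N)+1$ and $\rho(N')\le\rho(N)+1$.
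\end{proof}

\section{The vanishing theorem}

\subsection{The bound on weights}\label{sec:weights}

\begin{proof}[Proof of Theorem \ref{IntroWeights}]
Let $r=\dim(\supp(E)\cup\{\fm\})$, so that $r\le n$. We prove by induction on $r$, for all rings at once, that only exponents $w$ with
$$
n-\rho(N)\le w\le n+r
$$
are needed. The case $r=0$ is Proposition \ref{prop:isolated}.

Let $r>0$. The module $\Ext^2_R(N,N)$ is supported in $\IPD(N)$, which contains no generic point of $\supp(E)$. By prime avoidance, some $x\in\fm$ annihilates $\Ext^2_R(N,N)$ and satisfies $\dim(\supp(E)\cap V(x))<r$. Apply Proposition \ref{prop:deform} to $G_N$ and $x$, obtaining $Q'$, $N'$ and $G_{N'}=G'$.

As in Kn\"orrer's construction, we enlarge $E$ by a factorization of rank one. Let $K$ be the matrix factorization of $-x^2y$ over $Q'$ whose odd-to-even map is $y$ and whose even-to-odd map is $-x^2$. Put $E'=E\otimes_QK^*$. This is a matrix factorization of $f_1+x^2y$, and its support is $\supp(E)\cap V(x)$, regarded as a subset of $V(y)=\Spec Q$. This set has dimension less than $r$ and meets $\IPD(N')$ at most in the closed point.

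The natural map from $K$ onto $Q'/y$, placed in even degree, has contractible kernel. For any matrix factorization $F'$ of $f_1+x^2y$ it therefore induces a quasi-isomorphism
$$
\Hom_{Q'}(E',F')\cong K\otimes_{Q'}(E^*\otimes_QF')\longrightarrow\Hom_Q(E,F'/yF').
$$
Since $E_{N'}/yE_{N'}=E_N$ and $\psi$ commutes with extension of scalars, we obtain
$$
\chi(E,\psi^iE_N)=\chi(E',\psi^iE_{N'})\quad\text{for all }i\ge0 .
$$
By induction, the right side involves only exponents $w$ with
$$
\dim Q'-\rho(N')\le w\le(n+1)+(r-1).
$$
The inequality of Proposition \ref{prop:deform} finishes the proof.
\end{proof}

\subsection{Vanishing of $h_c$ and $\eta_c$}

We return to an arbitrary regular local ring $Q$. The passage from $\Ext$ to $\Tor$ rests on the following result.

\begin{lem}[Dao; see {\cite[5.9 and 5.10]{Walker}}]\label{lem:dao}
Let $M$ be a maximal Cohen-Macaulay $R$-module and $M^*=\Hom_R(M,R)$. If $\Tor^R_i(M,N)$ has finite length for $i\gg0$, then so does $\Ext^i_R(M^*,N)$, and $\eta^R_c(M,N)=(-1)^ch^R_c(M^*,N)$.
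\end{lem}

\begin{proof}[Proof of Theorem \ref{IntroMain}]
Replacing $M$ or $N$ by a syzygy leaves $s(M)$ and $s(N)$ unchanged and, as $R$ is Gorenstein, only changes the signs of the invariants. So we may assume both modules are maximal Cohen-Macaulay. Then $\IPD(M^*)=\IPD(M)$, and by Lemma \ref{lem:dao} it is enough to treat $h_c$.

There is a flat local extension of $Q$ that is complete, has algebraically closed residue field, and has maximal ideal generated by $\fm$. It is regular of dimension $n$. Extending scalars to it preserves lengths and replaces $\IPD(M)$ and $\IPD(N)$ by their preimages, which have the same dimensions. We may therefore impose Assumptions \ref{assume}. Choose $f_1,\dots,f_c$ as in Proposition \ref{prop:hypersurface}, and set
$$
b(i,i'):=\chi(\psi^iE_M,\psi^{i'}E_N),\qquad i,i'\ge0 .
$$
Here $\psi^iE_M$ is formed in the Grothendieck group with supports in $\supp(E_M)$, and likewise for $N$. By Lemma \ref{lem:supports}(2), we must show that $b(0,0)=0$.

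The class $\psi^iE_M$ is a combination of matrix factorizations whose supports meet $\IPD(N)$ at most in $\fm$. By Theorem \ref{IntroWeights},
$$
b(i,i')=\sum_{w'=n-\rho(N)}^{2n}a_{w'}(i)\,\ell^{i'w'}.
$$
Inverting a Vandermonde matrix expresses each function $a_{w'}$ as a linear combination of finitely many of the functions $b(-,i')$. By \eqref{symmetry}, Theorem \ref{IntroWeights} applies to these with the roles of $M$ and $N$ reversed. Hence
$$
b(i,i')=\sum_{w=n-\rho(M)}^{2n}\ \sum_{w'=n-\rho(N)}^{2n}a_{w,w'}\,\ell^{iw+i'w'}
$$
for some rational numbers $a_{w,w'}$. By \eqref{range}, every term has $w+w'>n$. But $b(i,i)=\ell^{in}b(0,0)$ by \eqref{scaling}. The functions $i\mapsto\ell^{iw}$ for distinct $w$ are linearly independent, so $b(0,0)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{IntroCor}]
In case (1), $\rho(M)+\rho(N)\le d+\frac12(s(M)+s(N)+2)<d+c$. If $R$ is regular there is nothing to prove; otherwise $s(M)$ and $s(N)$ are at most $\dim\Nonreg(R)$. So (2) is a special case of (1), and in case (3) both $\rho(M)$ and $\rho(N)$ are at most $(d+c-1)/2$. Since $\rho\le d$ always, the sum $\rho(M)+\rho(N)$ is at most $2d$ in case (4) and at most $d+\lceil d/2\rceil$ in case (5). Thus \eqref{range} holds in each case.
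\end{proof}

Dao \cite[6.3]{DaoAsymptotic} proved that, when $Q$ is unramified, the vanishing of $\eta^R_c(M,N)$ makes the pair $(M,N)$ $c$-Tor-rigid. This gives:

\begin{cor}
In the situation of Theorem \ref{IntroMain}, assume $Q$ contains a field or is unramified. If $\Tor^R_i(M,N)=0$ for $m\le i<m+c$, where $m\ge0$, then $\Tor^R_i(M,N)=0$ for all $i\ge m$.
\end{cor}

\subsection{Sharpness}

\begin{proof}[Proof of Theorem \ref{IntroSharp}]
Choose integers $a\le\lceil(d+s)/2\rceil$ and $b\le\lceil(d+t)/2\rceil$ with $a+b=d+c$. Both are at most $d$, so both are at least $c$. Let $Q$ be the localization of $k[x_1,\dots,x_a,y_1,\dots,y_b]$ at the origin. Let $f_1,\dots,f_c$ be general bilinear forms in $x$ and $y$, so that $W=\sum_if_iT_i$ is a general trilinear form. The $f_i$ form a regular sequence, since this is an open condition satisfied by $f_i=x_iy_i$. Put
$$
R=Q/(f_1,\dots,f_c),\qquad M=Q/(y_1,\dots,y_b),\qquad N=Q/(x_1,\dots,x_a).
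$$

If $(x,y)$ is a geometric point of $V(f_1,\dots,f_c)$ at which this scheme is not smooth, then for some $T\ne0$ all partial derivatives of $W$ vanish at $(x,y,T)$. By Bertini's theorem, the zero scheme of $W$ in $\bP^{a-1}\times\bP^{b-1}\times\bP^{c-1}$ is smooth. Hence $x=0$ or $y=0$.

Suppose $y=0$ and $x\ne0$. Then $(x,T)$ is a common zero in $\bP^{a-1}\times\bP^{c-1}$ of the $b$ general bilinear forms $\partial W/\partial y_j$. Their zero set has dimension $a+c-2-b$, and is empty if this number is negative. Consequently
$$
\dim\big(\Nonreg(R)\cap V(y)\big)\le\max(0,a+c-1-b)=\max(0,2a-d-1)\le s .
$$
In the same way, $\dim(\Nonreg(R)\cap V(x))\le t$. These two sets cover $\Nonreg(R)$ and contain $\IPD(M)$ and $\IPD(N)$, respectively. This proves the three inequalities.

Finally, $\Ext^*_Q(M,N)$ is a single copy of $k$ in degree $b$, and $\Tor_*^Q(M,N)$ is a single copy of $k$ in degree $0$. Filter the Shamash-Eisenbud resolution of $M$ by divided power degree. The resulting spectral sequences for $\Ext_R$ and $\Tor^R$ degenerate for reasons of parity. They show that $\Ext^{b+2i}_R(M,N)$ and $\Tor^R_{2i}(M,N)$ have length $\binom{i+c-1}{c-1}$ for $i\ge0$, and that all other $\Ext$ and $\Tor$ modules are zero. Thus
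$$
\eta^R_c(M,N)=(-1)^b\,h^R_c(M,N)=\frac{1}{2^c\,c!},
$$
which is non-zero.
\end{proof}

If $M$ has complexity at most $e$, then $\eta^R_e(M,N)$ is defined just as $\eta^R_c(M,N)$ is, using the coefficients of $i^{e-1}$. One might hope that it vanishes when $s(M)+s(N)\le2e-3$. This is false.

\begin{ex}\label{ex:complexity}
Let $e\ge3$, let $B$ be the local ring at the origin of the quadric $x_0y_0+\dots+x_ey_e=0$ over $\mathbb C$, and let $N=B/(x_0,\dots,x_e)$. The theorem of Roberts and Srinivas \cite{RS}, applied to the difference of the two rulings of the quadric, gives a $B$-module $M$ of finite length and finite projective dimension whose intersection multiplicity $\chi^B(M,N)$ is non-zero. For $m\gg0$, both are modules over
$$
R=B/(x_1y_1^m,\dots,x_ey_e^m),
$$
a complete intersection of codimension $e+1$. Over $R$, the module $M$ has complexity at most $e$ and $s(M)=0$. The module $N$ is free wherever $y_0\cdots y_e\ne0$, so $s(N)\le e\le 2e-3$. Nevertheless, by change of rings \cite[4.3]{DaoAsymptotic}, $\eta^R_e(M,N)$ is a non-zero multiple of $\chi^B(M,N)$.
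\end{ex}

\appendix
\section{\'Etale Chern characters with supports}\label{app}

We keep Assumptions \ref{assume}. For a scheme $Z$ of finite type over $Q$ and a closed subset $F$, write
$$
H^i_F(Z):=\big(\varprojlim_\nu H^i_F(Z_{\mathrm{et}},\Z/\ell^\nu)\big)\otimes\bQ .
$$
The groups in the limit are finite, by Gabber's finiteness theorem \cite[XIII]{ILO}, so the usual long exact sequences survive the limit. We trivialize Tate twists by choosing roots of unity in $Q$.

For closed sets $F\subseteq Y\subseteq Z$ there is a product $H^a_F(Y)\times H^b_Y(Z)\to H^{a+b}_F(Z)$, compatible with the ordinary cup product. An effective Cartier divisor $D$ has a class $\cl(D)\in H^2_D(Z)$, which is additive in $D$ and lifts $c_1(\cO(D))$. Vector bundles on arbitrary $Q$-schemes have Chern classes, and hence a Chern character $\chet$. For these facts see \cite[Cycle, \S\S1--2]{SGA45} and \cite[XVI, \S\S1--2]{ILO}.

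\subsection{Theorems of Gabber}

\begin{thm}[Gabber]\label{thm:gabber}
Let $S\subseteq V$ be a non-empty closed subset of dimension $s$.
\begin{enumerate}
\item $H^i(S\setminus\{\fm\})=0$ for $i\ge2s$.
\item $H^i_S(V)=0$ for $i<d-s$.
\item For a closed immersion $Y\subseteq P$ of codimension $r$ between regular schemes of finite type over $Q$, the Gysin maps $H^{i-2r}(Y)\to H^i_Y(P)$ are isomorphisms. They are compatible with composition of immersions, and for $r=1$ they are given by multiplication by $\cl(Y)$.
\end{enumerate}
\end{thm}

Part (1) is \cite[XVIII-A, 1.1]{ILO}, and (3) is absolute purity \cite[XVI, \S\S2--3]{ILO}. The local Lefschetz theorem \cite[1.1.1]{CS} says that the cohomology of a local complete intersection, with supports in the closed point, vanishes below its dimension. The local rings of $V$ at points of $S$ are complete intersections of dimension at least $d-s$, so (2) is the global form of that statement; see \cite[XIV, \S1]{SGA2}.

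If $P$ is regular and $Y$ is any closed subset of codimension at least $r$, then stratifying $Y$ and using (3) shows that $H^i_Y(P)=0$ for $i<2r$. In particular, if $Y$ is integral of codimension $r$, the Gysin class of its regular locus extends uniquely to a class $\cl_P(Y)\in H^{2r}_Y(P)$.

\subsection{The difference construction and degrees}

Let $\phi:\cV'\to\cV$ be a map of vector bundles on $Z$ that is an isomorphism off $F$. We define $\chet(\phi)\in H^*_F(Z)$ by the difference construction familiar from topology. Let $Z^{(2)}$ be the non-separated scheme obtained by gluing two copies of $Z$ along $Z\setminus F$, and let $\kappa:Z^{(2)}\to Z$ be the fold map. Restriction to the second copy is split by $\kappa^*$, so by excision there is an exact sequence
$$
0\to H^*_F(Z)\to H^*(Z^{(2)})\to H^*(Z)\to0 .
$$
Use $\phi$ to glue $\cV$ on the first copy to $\cV'$ on the second, obtaining a vector bundle $\cV_\phi$, and set
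$$
\chet(\phi):=\chet(\cV_\phi)-\chet(\kappa^*\cV')\in H^*_F(Z).
$$
This class commutes with pull-back, is additive in short exact sequences of such maps, and has image $\chet(\cV)-\chet(\cV')$ in $H^*(Z)$. For the inclusion $\cL(-D)\to\cL$ we have $\cV_\phi=\kappa^*(\cL(-D))\otimes\cO(D_1)$, where $D_1$ is the divisor $D$ in the first copy. In the notation of \eqref{elementary}, it follows that
\begin{equation}\label{elementaryet}
\chet\big(\cL(-D)\to\cL\big)=e^{\lambda}\,\frac{1-e^{-\delta}}{\delta}\cdot\cl(D).
\end{equation}

\begin{prop}\label{prop:homnum}
Let $Z$ be a normal integral projective $Q$-scheme of dimension $d$, with closed fiber $F\ne Z$. Let $\phi$ and $\phi'$ be maps of vector bundles on $Z$ that are filtered with elementary quotients whose divisors lie in $F$. Let $\cN$ be a vector bundle with a full flag of subbundles, and let $j+q=d$. If
$$
(\chet_j(\phi)-\chet_j(\phi'))\cdot\chet_q(\cN)=0\quad\text{in }H^{2d}_F(Z),
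$$
then $\deg\big((\ch_j(\phi)-\ch_j(\phi'))\cap\ch_q(\cN)\cap[Z]\big)=0$.
\end{prop}

\begin{proof}
By \eqref{elementaryet} and \eqref{elementary}, the cohomology class and the zero-cycle have the forms $\sum_a\gamma_a\cdot\cl(D_a)$ and $\sum_a\gamma_a\cap[D_a]$. Here the $D_a$ are effective Cartier divisors in $F$, and each $\gamma_a$ is the same rational polynomial of degree $d-1$ in first Chern classes of line bundles in both expressions. Every line bundle is a difference of very ample ones. So we may embed $Z$, with codimension $r$ say, in a product $P$ of projective spaces over $Q$, in such a way that all these line bundles extend to $P$.

Let $m$ be the dimension of the closed fiber $P_k$, so that $d+r=n+m$. Consider the linear form
$$
\textstyle\int:\ H^{2d}_F(Z)\xrightarrow{\ \cdot\,\cl_P(Z)\ }H^{2d+2r}_F(P)\to H^{2n+2m}_{P_k}(P)\cong H^{2m}(P_k)\cong\bQ_\ell .
$$
It suffices to show that $\int\gamma\cdot\cl(D)=\deg(\gamma\cap[D])$ for each pair $(\gamma,D)=(\gamma_a,D_a)$.

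Write $[D]=\sum_im_i[Y_i]$, where the $Y_i$ are integral subvarieties of $P_k$ of dimension $d-1$. Then
$$
\cl(D)\cdot\cl_P(Z)=\sum_im_i\cl_P(Y_i)\quad\text{in }H^{2r+2}_F(P).
$$
Indeed, this may be checked after removing from $P$ a closed subset of codimension at least $r+2$. Since $Z$ is normal, we may then assume that $Z$ and the $Y_i$ are regular, and the equality follows from the additivity of $\cl$ and Theorem \ref{thm:gabber}(3). By the same theorem, $\cl_P(Y_i)$ corresponds under purity for $P_k\subseteq P$ to the usual cycle class of $Y_i$ in $P_k$. Cycle classes on the smooth projective $k$-variety $P_k$ compute intersection numbers, so
$$
\textstyle\int\gamma\cdot\cl(D)=\sum_im_i\deg(\gamma\cap[Y_i])=\deg(\gamma\cap[D]),
$$
as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABCodim} L.~L. Avramov and R.-O. Buchweitz, \emph{Homological algebra modulo a regular sequence with special attention to codimension two}, J. Algebra \textbf{230} (2000), 24--67.

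\bibitem{ABSupport} L.~L. Avramov and R.-O. Buchweitz, \emph{Support varieties and cohomology over complete intersections}, Invent. Math. \textbf{142} (2000), 285--318.

\bibitem{BMTW} M.~K. Brown, C.~Miller, P.~Thompson, and M.~E. Walker, \emph{Adams operations on matrix factorizations}, Algebra Number Theory \textbf{11} (2017), 2165--2192; arXiv:1610.09907.

\bibitem{BvS} R.-O. Buchweitz and D.~van Straten, \emph{An index theorem for modules on a hypersurface singularity}, Mosc. Math. J. \textbf{12} (2012), 237--259.

\bibitem{BW} J.~Burke and M.~E. Walker, \emph{Matrix factorizations in higher codimension}, Trans. Amer. Math. Soc. \textbf{367} (2015), 3323--3370.

\bibitem{CD} O.~Celikbas and H.~Dao, \emph{Asymptotic behavior of Ext functors for modules of finite complete intersection dimension}, Math. Z. \textbf{269} (2011), 1005--1020.

\bibitem{CS} K.~\v{C}esnavi\v{c}ius and P.~Scholze, \emph{Purity for flat cohomology}, Ann. of Math. (2) \textbf{199} (2024), 51--180; arXiv:1912.10932.

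\bibitem{DaoAsymptotic} H.~Dao, \emph{Asymptotic behavior of Tor over complete intersections and applications}, arXiv:0710.5818.

\bibitem{DaoDecent} H.~Dao, \emph{Decent intersection and Tor-rigidity for modules over local hypersurfaces}, Trans. Amer. Math. Soc. \textbf{365} (2013), 2803--2821.

\bibitem{DK} H.~Dao and K.~Kurano, \emph{Hochster's theta pairing and numerical equivalence}, J. K-Theory \textbf{14} (2014), 495--525.

\bibitem{SGA45} P.~Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.

\bibitem{Eisenbud} D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. \textbf{260} (1980), 35--64.

\bibitem{Fulton} W.~Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem{GS} H.~Gillet and C.~Soul\'e, \emph{Intersection theory using Adams operations}, Invent. Math. \textbf{90} (1987), 243--277.

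\bibitem{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, Documents Math\'ematiques 4, Soc. Math. France, 2005.

\bibitem{ILO} L.~Illusie, Y.~Laszlo, and F.~Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque \textbf{363--364} (2014).

\bibitem{JST} D.~A. Jorgensen, L.~M. \c{S}ega, and P.~Thompson, \emph{Asymptotic behavior of Ext for pairs of modules of large complexity over graded complete intersections}, Math. Z. \textbf{302} (2022); arXiv:2012.10670.

\bibitem{KR} K.~Kurano and P.~C. Roberts, \emph{Adams operations, localized Chern characters, and the positivity of Dutta multiplicity in characteristic $0$}, Trans. Amer. Math. Soc. \textbf{352} (2000), 3103--3116.

\bibitem{MPSW} W.~F. Moore, G.~Piepmeyer, S.~Spiroff, and M.~E. Walker, \emph{The vanishing of a higher codimension analogue of Hochster's theta invariant}, Math. Z. \textbf{273} (2013), 907--920; arXiv:1110.2442.

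\bibitem{PVWitten} A.~Polishchuk and A.~Vaintrob, \emph{Algebraic construction of Witten's top Chern class}, Contemp. Math. \textbf{276} (2001), 229--249.

\bibitem{PV} A.~Polishchuk and A.~Vaintrob, \emph{Chern characters and Hirzebruch-Riemann-Roch formula for matrix factorizations}, Duke Math. J. \textbf{161} (2012), 1863--1926.

\bibitem{Roberts} P.~C. Roberts, \emph{Multiplicities and Chern classes in local algebra}, Cambridge Tracts in Math. 133, Cambridge Univ. Press, 1998.

\bibitem{RS} P.~C. Roberts and V.~Srinivas, \emph{Modules of finite length and finite projective dimension}, Invent. Math. \textbf{151} (2003), 1--27.

\bibitem{Walker} M.~E. Walker, \emph{Chern characters for twisted matrix factorizations and the vanishing of the higher Herbrand difference}, arXiv:1404.0352.

\bibitem{WalkerTheta} M.~E. Walker, \emph{On the vanishing of Hochster's $\theta$ invariant}, Ann. K-Theory \textbf{2} (2017); arXiv:1402.0805.

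\end{thebibliography}

\end{document}
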